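\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title{Unlikely Intersections and Periodic Orbits of the Standard Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the part of the Kupka--Smale theorem concerning periodic orbits holds inside Chirikov's standard family. Outside a countable set of parameters, every periodic orbit is either hyperbolic, or elliptic with irrational rotation number and non-zero first Birkhoff invariant. In particular, all elliptic orbits are stable.

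For the same parameters, the multipliers of different orbits are algebraically independent, apart from the symmetries of the map and from the periods $1$, $2$, and $4$. The non-degeneracy of periodic orbits extends to standard maps with more degrees of freedom, such as the Froeschl\'e map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is Chirikov's standard family \cite{Chirikov} of area-preserving maps
\[ f_k(x,y) = (x+y+k\sin x,\ y+k\sin x), \qquad k \in \R, \]
of the torus $\T^2$, where $\T = \R/2\pi\Z$. Our purpose is to show that, for all but countably many $k$, its periodic orbits are as non-degenerate as those of a generic area-preserving map. The \emph{multipliers} and the \emph{trace} of a periodic orbit of minimal period $n$ are the eigenvalues and the trace of $Df_k^n$ at any of its points. The orbit is \emph{hyperbolic} if its multipliers are off the unit circle and \emph{elliptic} if they are not real. Countable sets are allowed to be finite.

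By the theorem of Kupka \cite{Kupka} and Smale \cite{Smale}, a generic diffeomorphism has only hyperbolic periodic points, and their invariant manifolds meet transversally. Robinson \cite{Robinson} proved the conservative version, in which non-resonant elliptic points are also allowed. These proofs perturb the map near one orbit at a time, so they say nothing about a prescribed family. Some orbit of $f_k$ could a priori stay parabolic, or resonant, or without twist, on a whole interval of parameters.

For polynomial maps, the periodic points are algebraic functions of the parameters and can be continued to a region where the dynamics is understood. A Kupka--Smale theorem for polynomial automorphisms of $\C^2$ was proved by Buzzard, Hruska, and Ilyashenko \cite{BHI}, and the independence of multipliers for polynomials in one variable by Gorbovickis \cite{Gorbovickis}. The periodic points of $f_k$ are instead solutions of transcendental equations, and new ones of a given period keep appearing as $k$ grows.

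Particular orbits of the standard map are well understood. Aubry and Abramovici \cite{AA} introduced the anti-integrable limit $k \to \infty$, which accounts for the orbits along which $\sin x$ stays small; see \cite{MM} for more degrees of freedom. Those orbits are hyperbolic. On the other hand, Duarte \cite{Duarte} found infinitely many elliptic islands for a residual set of large parameters, and this picture was refined by Gorodetski \cite{Gorodetski}. In a different direction, Arnaud, Massetti, and Sorrentino \cite{AMS} showed, for a wide class of analytic families of twist maps, that only finitely many parameters admit a whole Lagrangian torus of periodic points with a given rotation vector. To our knowledge, it was not known whether there is even one $k$ for which all periodic orbits of $f_k$ are non-degenerate.

Our point of view is that a degenerate orbit of period $n$ solves $n+1$ equations in $n$ unknowns, so it is an unlikely intersection. If such an orbit exists for uncountably many $k$, then it exists along an analytic branch parametrized by $k$. A theorem of Ax \cite{Ax} implies that, along any branch, the function $k$ is transcendental over the field generated by the coordinates of the orbit. Hence there is a non-archimedean absolute value for which $k$ is large while the coordinates stay bounded. With respect to it, \emph{every} orbit is in the anti-integrable regime, even if it is elliptic for the real parameters we started from.

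Treating a generic parameter as a variable in order to apply functional transcendence is a known device, see \cite{BMZ} and \cite{BKW}. Ax's theorem has also been used recently to show that Gaussian mixtures have finitely many critical points, see \cite{AR}, \cite{Okuno}, and the work of Wang cited in the latter. Proposition \ref{prop:finite} below is an argument of that kind.

In Section \ref{sec:branches}, we set up the equations for an arbitrary trigonometric potential in any number of degrees of freedom. Section \ref{sec:ax} contains the application of Ax's theorem. We treat multipliers in Section \ref{sec:multipliers} and the twist condition in Section \ref{sec:birkhoff}. Together, these two sections give our main result.

\begin{thm}\label{thm:main}
There is a countable set $E \subset \R$ such that the following hold for every $k \in \R \setminus E$:
\begin{enumerate}
\item The multipliers of every periodic orbit of $f_k$ are transcendental. In particular, every periodic orbit is hyperbolic or elliptic, and no multiplier is a root of unity.
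\item Every elliptic periodic orbit of $f_k$ has non-zero first Birkhoff invariant.
\end{enumerate}
\end{thm}

By Moser's twist theorem \cite[\S\S 32--34]{SM}, every elliptic periodic point of such an $f_k$ is then surrounded by arbitrarily small invariant curves of the return map and is Lyapunov stable. A countably infinite exceptional set is unavoidable, because the fixed point $(\pi,0)$ has trace $2-k$.

We do not prove the other part of the Kupka--Smale theorem, the transversality of invariant manifolds. Saddle connections are excluded by a theorem of Ushiki \cite{Ushiki}, but a tangency is not a condition on finitely many iterates and our method does not reach it.

Part (1) is a special case of Theorem \ref{thm:multipliers}, which also yields the following statement on the Froeschl\'e map.

\begin{thm}\label{thm:froeschle}
Let $a,b,c$ be non-zero real numbers with $a^{-1} \pm b^{-1} \pm c^{-1} \neq 0$ for all choices of signs, and let $V(\theta_1,\theta_2) = a\cos\theta_1 + b\cos\theta_2 + c\cos(\theta_1+\theta_2)$. For all but countably many $k \in \R$, all multipliers of all periodic orbits of the map $(x,y) \mapsto (x+y+k\nabla V(x),\ y+k\nabla V(x))$ of $\T^4$ are transcendental.
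\end{thm}

In Sections \ref{sec:relations} and \ref{sec:independence}, we compare different orbits of $f_k$. An orbit is determined by the sequence $(x_j)_{j \in \Z}$ of its first coordinates. We call two orbits \emph{equivalent} if their sequences are related by a combination of a shift, the reversal $j \mapsto -j$, and the reflection $x \mapsto -x$. Equivalent periodic orbits have the same trace, and there is almost no other relation.

\begin{thm}\label{thm:independence}
The countable set $E$ can be chosen so that the following holds as well. Let $k \in \R \setminus E$ and let $T_1,\hdots,T_N$ be the traces of pairwise inequivalent periodic orbits of $f_k$ whose minimal periods do not divide $4$. Then $k,T_1,\hdots,T_N$ are algebraically independent over $\Q$.
\end{thm}

For instance, the Lyapunov exponents of the hyperbolic orbits among these are linearly independent over $\Q$.

An example explains the restriction on the period. For large $k$, we can find four solutions $\theta \in (0,\pi)$ of $k\sin\theta + 2\theta \in 2\pi\Z$. Any two of them give an orbit $(\theta,\theta',-\theta,-\theta')$ of period $4$. We obtain six inequivalent orbits whose traces are polynomials in $k$ and four cosines, so they are algebraically dependent over $\Q(k)$. The orbits of period $1$ and $2$ with all $x_j \in \{0,\pi\}$ even have traces in $\Z[k]$.

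\section{Configurations and branches}\label{sec:branches}

Let $d \geq 1$ and let $V$ be a real trigonometric polynomial on $\T^d$. We consider the maps
\[ f_{V,k}(x,y) = (x+y+k\nabla V(x),\ y+k\nabla V(x)) \]
of $\T^d \times \T^d$. The standard family corresponds to $d=1$ and $V = -\cos$. Let $R$ be the ring of all complex trigonometric polynomials on $\T^d$, which is a ring of Laurent polynomials in $d$ variables.

\begin{defn}
We call $V$ \emph{tame} if $R$ is integral over $\C[\partial_1V,\hdots,\partial_dV]$ or, equivalently, if the map $\nabla V: (\C/2\pi\Z)^d \to \C^d$ is proper. We call $V$ \emph{Morse} if $\det\Hess V$ is non-zero at every zero of $\nabla V$ in $\C^d$.
\end{defn}

If $d=1$, then every non-constant $V$ is tame, since $V'$ has terms of both positive and negative degree. The potential $-\cos$ is tame and Morse.

The first coordinates along an orbit of $f_{V,k}$ satisfy
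\begin{equation}\label{eq:recurrence}
x_{j+1} - 2x_j + x_{j-1} \equiv k\nabla V(x_j) \pmod{2\pi\Z^d},
\end{equation}
and the second coordinates are $y_j = x_j - x_{j-1}$. The next definition lifts this equation to $\C^d$, for several periodic orbits at once.

\begin{defn}
A \emph{pattern} consists of a finite set $J$, a permutation of $J$ that we write as $j \mapsto j+1$, and vectors $m_j \in \Z^d$ for $j \in J$. For $x \in (\C^d)^J$, we set
\[ \sigma_j = x_{j+1} - 2x_j + x_{j-1} + 2\pi m_j. \]
A \emph{configuration} is a point $(k,x) \in \C \times (\C^d)^J$ such that
\begin{equation}\label{eq:configuration}
\sigma_j = k\nabla V(x_j) \qquad (j \in J).
\end{equation}
A \emph{branch} is a holomorphic map $x: D \to (\C^d)^J$ on an open disc $D \subset \C \setminus \{0\}$ such that $(k,x(k))$ is a configuration for all $k \in D$.
\end{defn}

There are countably many patterns. After a choice of lifts, any finite collection of periodic orbits of $f_{V,k}$ gives a configuration, with one cycle of $J$ for each orbit. We regard data indexed by a cycle of length $n$ as $n$-periodic sequences indexed by $\Z$. The \emph{monodromy} of such a cycle is
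\begin{equation}\label{eq:monodromy}
M = \begin{pmatrix} b_n & -I \\ I & 0\end{pmatrix} \cdots \begin{pmatrix} b_1 & -I \\ I & 0\end{pmatrix}, \qquad b_j = 2I + k\Hess V(x_j).
\end{equation}
For a periodic orbit, this is the matrix of $Df_{V,k}^n$ in the coordinates $(x_1,x_0)$. We also introduce the operator
\[ (Lu)_j = u_{j+1} + u_{j-1} - b_ju_j \]
and write $S(\lambda)$ for the space of sequences with $u_{j+n} = \lambda u_j$ for all $j \in \Z$. Then $\lambda$ is an eigenvalue of $M$ if and only if $Lu=0$ has a non-zero solution in $S(\lambda)$.

Given a branch, we view $k$ and the coordinates of the $x_j$ as elements of the field $\M$ of meromorphic functions on $D$. Everything in the previous paragraph makes sense over $\M$. Branches will be produced by the following lemma.

\begin{lem}\label{lem:spread}
Let $B$ be a complex analytic subset of an open subset of $\C \times \C^N$. If the first coordinate $k$ takes uncountably many values on $B$, then $B$ contains the graph of a holomorphic map $D \to \C^N$, for some open disc $D \subset \C \setminus \{0\}$.
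\end{lem}

\begin{proof}
Passing repeatedly to the singular locus, we write $B$ as a countable union of connected complex manifolds. On one of them, $k$ is not constant. That manifold has a point where $k \neq 0$ and $dk \neq 0$, and $k$ has a local holomorphic section through this point.
\end{proof}

\section{Independence of the parameter}\label{sec:ax}

We need the following case of \cite[Theorem 3]{Ax}.

\begin{thm}[Ax]\label{thm:ax}
Let $r \geq 1$ and let $z_1,\hdots,z_r$ be holomorphic functions on a disc that are linearly independent over $\Q$ modulo constants. Then the field $\C(z_1,\hdots,z_r,e^{iz_1},\hdots,e^{iz_r})$ has transcendence degree at least $r+1$ over $\C$.
\end{thm}

Given a branch $x$, let $z = (z_1,\hdots,z_r)$ be a maximal subfamily of the coordinates of the $x_j$ that is linearly independent over $\Q$ modulo constants. It may be empty. All coordinates of the $x_j$ and of the $\sigma_j$ are polynomials of degree at most $1$ in $z$ with complex coefficients.

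\begin{prop}\label{prop:independent}
Suppose that $V$ is tame. For every branch, the functions $k,z_1,\hdots,z_r$ are algebraically independent over $\C$.
\end{prop}

\begin{proof}
This is clear for $r=0$. By \eqref{eq:configuration}, the coordinates of $\nabla V(x_j)$ lie in $\C(k,z)$. As $V$ is tame, $P(x_j)$ is then algebraic over $\C(k,z)$ for every $P \in R$ and $j \in J$. This applies in particular to $e^{iz_1},\hdots,e^{iz_r}$. By Theorem \ref{thm:ax}, the field $\C(k,z)$ has transcendence degree at least $r+1$.
\end{proof}

Fix a real number $\kappa > 1$. For tame $V$, Proposition \ref{prop:independent} allows us to define two non-archimedean absolute values on $\C(k,z)$ by
\[ |P|_k = \kappa^{\deg_k P}, \qquad |P|_z = \kappa^{\deg_z P} \qquad (0 \neq P \in \C[k,z]), \]
where $\deg_z$ is the total degree in $z$. A non-archimedean absolute value extends to every field extension: one uses the Gauss norm for a transcendence basis and then extends to an algebraic extension. We fix extensions of $|\cdot|_k$ and $|\cdot|_z$ to $\M$. Both are trivial on $\C$. For vectors, we take the maximum over the coordinates. The two properties of $|\cdot|_k$ that matter are
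\begin{equation}\label{eq:antiintegrable}
|k|_k = \kappa \qquad \text{and} \qquad |\sigma_j|_k \leq 1 \quad (j \in J).
\end{equation}

Before using them, we record what the same count of transcendence degrees gives for a fixed parameter. This will not be needed later.

\begin{prop}\label{prop:finite}
Suppose that $V$ is tame and that $k \in \R \setminus \{0\}$. Then $f_{V,k}^n$ has finitely many fixed points for every $n \geq 1$. In particular, $f_{V,k}$ has no invariant torus of positive dimension consisting of periodic points.
\end{prop}

\begin{proof}
Otherwise the fixed points have an accumulation point, and those close to it lift to configurations with a common pattern. The complex analytic set of solutions $x$ of \eqref{eq:configuration} then has a component of positive dimension, so it contains the image of a non-constant holomorphic map from a disc. Define $z$ for this map as above; now $r \geq 1$. Since $k$ is a non-zero constant, the functions $e^{iz_l}$ are algebraic over $\C(z)$. This contradicts Theorem \ref{thm:ax}.
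\end{proof}

\section{Multipliers}\label{sec:multipliers}

In the next two lemmas, $x$ is a branch whose pattern has a single cycle, and $M$ is its monodromy. The lemmas say that $M$ is hyperbolic with respect to $|\cdot|_k$.

\begin{lem}\label{lem:hyperbolic}
Suppose that $V$ is tame and Morse. Then $M$ has no eigenvalue $\lambda \in \M$ with $|\lambda|_k = 1$.
\end{lem}

\begin{proof}
Let $\mathcal{O} \subset \M$ be the valuation ring of $|\cdot|_k$. By \eqref{eq:configuration} and \eqref{eq:antiintegrable}, we have $|\nabla V(x_j)|_k < 1$. As $V$ is tame and $\mathcal{O}$ is integrally closed, it follows that $P(x_j) \in \mathcal{O}$ for all $P \in R$. As $V$ is Morse, the Nullstellensatz provides $P_0,\hdots,P_d \in R$ with
\[ 1 = P_0\det\Hess V + P_1\partial_1V + \cdots + P_d\partial_dV. \]
Evaluating at $x_j$ shows that $\Hess V(x_j) \in \mathrm{GL}_d(\mathcal{O})$. Therefore $|b_jw|_k = \kappa|w|_k$ for every $w \in \M^d$.

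Suppose that $|\lambda|_k=1$ and that $u \in S(\lambda)$ satisfies $Lu=0$. The sequence $|u_j|_k$ is periodic, so it attains its maximum at some $j$. There we have
\[ \kappa|u_j|_k = |b_ju_j|_k = |u_{j+1}+u_{j-1}|_k \leq |u_j|_k, \]
and hence $u=0$.
\end{proof}

With one degree of freedom, we can do without the Morse condition. For $d=1$, we call a cycle or an orbit \emph{flat} if $V'(x_j) = V''(x_j) = 0$ for all $j$. Flat orbits do not depend on $k$ and their multipliers are equal to $1$.

\begin{lem}\label{lem:hyperbolic1}
Suppose that $d=1$, that $V$ is not constant, and that the cycle is not identically flat. Then $M$ has no eigenvalue $\lambda \in \M$ with $|\lambda|_k = 1$.
\end{lem}

\begin{proof}
Set $c_j = kV''(x_j)$. We claim that $|c_j|_k > 1$ unless $V'(x_j)=V''(x_j)=0$. If $\sigma_j = 0$, then $x_j$ is a constant zero of $V'$ and the claim is clear. Suppose that $\sigma_j \neq 0$, so that $|\sigma_j|_k=1$ and $|V'(x_j)|_k < 1$. By tameness, $w = e^{ix_j}$ satisfies $|w|_k=1$. Write $V'(x_j) = Cw^{-e}\prod_\alpha (w-\alpha)^{e_\alpha}$ with $C \in \C^\ast$, distinct $\alpha \in \C^\ast$, and positive integers $e_\alpha$. Exactly one $\alpha$ satisfies $|w-\alpha|_k<1$. Hence
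\[ c_j = \sigma_j\frac{V''(x_j)}{V'(x_j)} = i\sigma_j\Big(-e + \sum_\alpha \frac{e_\alpha w}{w-\alpha}\Big) \]
has absolute value greater than $1$, as claimed.

Thus $A = \{j \in \Z;\ |c_j|_k>1\}$ is periodic and non-empty, and $b_j = 2$ for $j \notin A$. Let $|\lambda|_k=1$ and let $u \in S(\lambda)$ satisfy $Lu=0$. Between two consecutive elements of $A$, the sequence $u$ is an arithmetic progression. So its terms there are rational linear combinations of the two outer ones, and the maximum of $|u_j|_k$ is attained on $A$. We conclude as in Lemma \ref{lem:hyperbolic}.
\end{proof}

\begin{thm}\label{thm:multipliers}
Let $V$ be a real trigonometric polynomial on $\T^d$. The following hold for all but countably many $k \in \R$:
\begin{enumerate}
\item If $V$ is tame and Morse, then all multipliers of all periodic orbits of $f_{V,k}$ are transcendental.
\item If $d=1$ and $V$ is not constant, then the same is true for all periodic orbits that are not flat.
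\end{enumerate}
\end{thm}

\begin{proof}
Fix a pattern with a single cycle and an algebraic number $\lambda \neq 0$. Let $B$ be the set of configurations with $\det(M-\lambda I)=0$; in case (2), we remove the closed set of flat ones. If $k$ takes uncountably many values on $B$, then Lemma \ref{lem:spread} gives a branch whose monodromy has the constant eigenvalue $\lambda$. As $|\lambda|_k=1$, this contradicts Lemma \ref{lem:hyperbolic} or Lemma \ref{lem:hyperbolic1}. There are countably many choices for the pattern and for $\lambda$, so the theorem follows.
\end{proof}

This proves Theorem \ref{thm:main}(1). For a fixed period, we can say more about the exceptional parameters.

\begin{cor}
Suppose that $V$ is tame and Morse and let $n \geq 1$. Every compact interval contains only finitely many $k$ for which $Df_{V,k}^n$ has the eigenvalue $1$ at some fixed point of $f_{V,k}^n$.
\end{cor}

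\begin{proof}
The pairs consisting of such a parameter and such a fixed point form a compact semianalytic set. It has finitely many connected components by \cite[Corollary 2.7]{BM}. The projection of each component to the $k$-line is connected, and it is countable by Theorem \ref{thm:multipliers}, so it is a point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:froeschle}]
We check that $V$ is tame and Morse. Set $\theta_3 = \theta_1+\theta_2$, $s_l = \sin\theta_l$, and $t_l = \cos\theta_l$, so that $-\nabla V = (as_1+cs_3,\ bs_2+cs_3)$. On a set where $\nabla V$ is bounded, the three numbers $|\operatorname{Im}\theta_l|$ differ by bounded amounts. Since one of them is the sum of the other two, they are all bounded. Hence $V$ is tame.

Next, we have
\[ (abc)^{-1}\det\Hess V = \frac{t_1t_2}{c} + t_3\Big(\frac{t_1}{b}+\frac{t_2}{a}\Big). \]
At a zero of $\nabla V$, we have $as_1 = bs_2 = -cs_3$. If this common value is $0$, then all $t_l$ are $\pm1$ and the right-hand side is non-zero by hypothesis. Otherwise, the identity $s_3 = s_1t_2+t_1s_2$ gives $t_1/b + t_2/a = -1/c$. The right-hand side is then $(t_1t_2-t_3)/c = s_1s_2/c \neq 0$.
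\end{proof}

\section{The first Birkhoff invariant}\label{sec:birkhoff}

For the rest of the article, $d=1$ and $V=-\cos$. For a configuration or a branch, we set $c_j = k\cos x_j$. Then
\begin{equation}\label{eq:circle}
\sigma_j = k\sin x_j, \qquad c_j^2 = k^2-\sigma_j^2, \qquad b_j = 2+c_j.
\end{equation}

Consider an elliptic periodic point of $f_k$ of minimal period $n$, with a multiplier $\lambda$ that is not a root of unity. By Birkhoff's normal form \cite[\S 23]{SM}, there is a complex-valued real analytic local coordinate $\xi$, centered at the point, in which $f_k^n$ becomes
\[ \xi \mapsto \lambda\xi(1+i\beta\xi\eta) + O_4, \qquad \eta = \bar{\xi}. \]
Here $\beta \in \R$, and $O_4$ stands for terms of order at least $4$ in $\xi$ and $\eta$. The number $\beta$ is the \emph{first Birkhoff invariant}; whether it vanishes does not depend on the choices made.

We express its vanishing through the following system in a scalar $\lambda \neq 0$ and four sequences $u \in S(\lambda)$, $v \in S(\lambda^{-1})$, $p \in S(\lambda^2)$, and $q \in S(1)$. Products of sequences are taken termwise.
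\begin{gather}
Lu = Lv = 0, \qquad u_{j+1}v_j - u_jv_{j+1} = 1, \qquad Lp = -\tfrac12\sigma u^2, \qquad Lq = -\sigma uv, \label{eq:jets}\\
\tau := \sum_{j=1}^n \Big(c_ju_j^2v_j^2 + 2\sigma_jv_j(u_jq_j+v_jp_j)\Big) = 0. \label{eq:tau}
\end{gather}

\begin{lem}\label{lem:criterion}
If $\beta=0$, then \eqref{eq:jets} and \eqref{eq:tau} have a common solution over $\C$.
\end{lem}

\begin{proof}
Let $x_j + X_j(\xi,\eta)$ be the first coordinate of the $j$-th iterate of the point with local coordinate $\xi$. The $X_j$ are power series without constant term, and \eqref{eq:recurrence} gives
\begin{equation}\label{eq:taylor}
(LX)_j = -\tfrac12\sigma_jX_j^2 - \tfrac16c_jX_j^3 + O_4.
\end{equation}
Let $u_j,v_j,p_j,q_j,t_j$ be the coefficients in $X_j$ of $\xi,\eta,\xi^2,\xi\eta,\xi^2\eta$ respectively. Since $\beta=0$, we have $X_{j+n}(\xi,\eta) = X_j(\lambda\xi,\lambda^{-1}\eta)+O_4$. So $u,v,p,q$ lie in the required spaces and $t \in S(\lambda)$. Comparing coefficients in \eqref{eq:taylor} yields the four equations involving $L$ in \eqref{eq:jets}, as well as
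\[ Lt = -\sigma(uq+vp) - \tfrac12cu^2v. \]
The sequences $v_jt_{j\pm1}$ are $n$-periodic. Hence
\[ -\tfrac12\tau = \sum_{j=1}^n v_j(Lt)_j = \sum_{j=1}^n t_j(Lv)_j = 0. \]

Finally, $W = u_{j+1}v_j-u_jv_{j+1}$ does not depend on $j$, and $W \neq 0$ because $(X_0,X_1)$ is a system of local coordinates. Dividing $v$ and $q$ by $W$ preserves the equations obtained so far and gives the remaining one.
\end{proof}

\begin{lem}\label{lem:twist}
Let $x$ be a branch whose pattern has a single cycle, of length $n$. Then every solution of \eqref{eq:jets} over $\M$ has $\tau \neq 0$.
\end{lem}

\begin{proof}
In this proof, we write $|\cdot|$ for $|\cdot|_k$, and $O(k^{-m})$ for an element of $\M$ of absolute value at most $\kappa^{-m}$. The elements $c_j+k$ and $c_j-k$ have difference $2k$ and product $-\sigma_j^2$. By \eqref{eq:antiintegrable}, one of them is $O(k^{-1})$. So there are signs $\epsilon_j = \pm1$ such that
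\begin{equation}\label{eq:cj}
c_j = \epsilon_jk + O(k^{-1}), \qquad |b_j| = \kappa.
\end{equation}

By Lemma \ref{lem:hyperbolic}, we have $|\lambda| \neq 1$. Replacing $j$ by $-j$ everywhere and changing the signs of $v$ and $q$ preserves \eqref{eq:jets} and $\tau$, and it inverts $\lambda$. We can therefore assume that $|\lambda|>1$.

There is then an index $j$ with $|u_j|>|u_{j-1}|$. The equation $Lu=0$ gives $|u_{j+1}| = \kappa|u_j|$ for this and all later indices, and hence for all $j$ because $u \in S(\lambda)$. Arguing backwards, we find that $|v_{j-1}| = \kappa|v_j|$ for all $j$. In particular, no $u_j$ or $v_j$ is zero, and
\[ \frac{u_{j+1}}{u_j} = b_j - \frac{u_{j-1}}{u_j} = b_j + O(k^{-1}), \qquad \frac{v_{j+1}}{v_j} = O(k^{-1}). \]
By \eqref{eq:jets}, the difference of these two quotients is $1/(u_jv_j)$. Thus
\begin{equation}\label{eq:green}
u_jv_j = b_j^{-1}\big(1+O(k^{-2})\big).
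\end{equation}

We now bound $q$ and $p$. If $|q_j|$ is maximal, then $\kappa|q_j| = |(Lq)_j| \leq \kappa^{-1}$. So $q_j = O(k^{-2})$ for all $j$. The sequence $\rho_j = p_j/u_j^2$ is periodic and satisfies
\[ \Big(\frac{u_{j+1}}{u_j}\Big)^2\rho_{j+1} - b_j\rho_j + \Big(\frac{u_{j-1}}{u_j}\Big)^2\rho_{j-1} = -\tfrac12\sigma_j. \]
If $|\rho_{j+1}|$ is maximal, then the left-hand side has absolute value $\kappa^2|\rho_{j+1}|$. So $\rho_j = O(k^{-2})$ for all $j$. It follows that
\[ \sigma_jv_j(u_jq_j+v_jp_j) = \sigma_j\big(u_jv_jq_j + (u_jv_j)^2\rho_j\big) = O(k^{-3}). \]

On the other hand, \eqref{eq:cj} and \eqref{eq:green} give
\[ c_ju_j^2v_j^2 = \frac{c_j}{(c_j+2)^2} + O(k^{-3}) = \frac{\epsilon_j}{k} - \frac{4}{k^2} + O(k^{-3}). \]
Summing over $j$, we obtain
\[ \tau = \frac{\epsilon_1+\cdots+\epsilon_n}{k} - \frac{4n}{k^2} + O(k^{-3}). \]
Recall that the absolute value is trivial on $\C$. Hence $|\tau| = \kappa^{-2}$ if the signs sum to zero, and $|\tau| = \kappa^{-1}$ otherwise.
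\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a pattern with a single cycle, of length $n$. Once $\lambda$ is given, each of $u,v,p,q$ is determined by $n$ consecutive terms. So the solutions $(k,x,\lambda,u,v,p,q)$ of \eqref{eq:configuration}, \eqref{eq:jets}, and \eqref{eq:tau} form an analytic subset of $\C \times \C^n \times \C^\ast \times \C^{4n}$. By Lemmas \ref{lem:spread} and \ref{lem:twist}, the coordinate $k$ takes countably many values on it.

Let $E$ consist of the real values that arise in this way from some pattern, together with the exceptions in Theorem \ref{thm:multipliers}. This set is countable. For $k \notin E$, part (1) holds, so the first Birkhoff invariant of every elliptic orbit is defined. It is non-zero by Lemma \ref{lem:criterion}.
\end{proof}

\section{Linear relations along a branch}\label{sec:relations}

In this section, $x$ is a branch for the standard family whose pattern may have several cycles. We write $[g]$ for the class of a holomorphic function $g$ modulo constants and set $a_j = [x_j]$, so that
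\begin{equation}\label{eq:classes}
[\sigma_j] = a_{j+1}-2a_j+a_{j-1}.
\end{equation}
We write $g \equiv h$ if $g-h$ is a constant in $2\pi\Z$. By \eqref{eq:recurrence}, two consecutive terms of a cycle determine all the others up to $\equiv$.

We first show that the $a_j$ satisfy only obvious linear relations. Let $I \subset J$ be maximal with the property that $a_l \neq 0$ for all $l \in I$ and $\sigma_l \neq \pm\sigma_{l'}$ for all distinct $l,l' \in I$.

\begin{prop}\label{prop:relations}
The following hold:
\begin{enumerate}
\item If $a_j=0$, then $x_j \in \pi\Z$.
\item The classes $a_l$ $(l \in I)$ are linearly independent over $\Q$, and every $a_j$ lies in the set $\Sigma = \{0\} \cup \{\pm a_l;\ l \in I\}$.
\item If $a_j = \epsilon a_{j'}$ with $\epsilon = \pm1$, then $x_j - \epsilon x_{j'} \in \pi\Z$.
\end{enumerate}
\end{prop}

\begin{proof}
If $x_j$ is constant, then $k\sin x_j = \sigma_j \in \C[z]$ forces $\sin x_j=0$ by Proposition \ref{prop:independent}. This proves (1).

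For $l \in I$, we have $\sigma_l \neq 0$ because $x_l$ is not constant. The elements $k \pm \sigma_l$ $(l \in I)$ are therefore pairwise distinct monic linear polynomials in $k$ over $\C(z)$. By Proposition \ref{prop:independent} and \eqref{eq:circle}, no non-empty product of distinct $c_l^2$ is a square in $\C(k,z)$. So for each $l \in I$, the field generated over $\C(k,z)$ by all $c_{l'}$ $(l' \in I)$ has an automorphism over $\C(k,z)$ that changes the sign of $c_l$ and fixes the other $c_{l'}$. It sends
\[ w_l := e^{ix_l} = \frac{c_l+i\sigma_l}{k} \]
to $-w_l^{-1}$ and fixes the other $w_{l'}$. Suppose that $\sum_{l \in I} n_la_l=0$ with $n_l \in \Z$. Then $\prod_{l \in I} w_l^{n_l}$ is constant. Applying the automorphism shows that $w_l^{2n_l}$ is constant, and so $n_l=0$.

Next, the identity $\sin^2 x_j - \sin^2 x_{j'} = \sin(x_j+x_{j'})\sin(x_j-x_{j'})$ shows that
\begin{equation}\label{eq:sines}
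\sigma_j = \pm\sigma_{j'} \quad \Longrightarrow \quad x_j+x_{j'} \in \pi\Z \ \text{ or } \ x_j-x_{j'} \in \pi\Z.
\end{equation}
If $a_j \neq 0$, then $\sigma_j = \pm\sigma_l$ for some $l \in I$ by maximality, and hence $a_j = \pm a_l$. This proves (2).

Part (3) follows from (1) if $a_j=0$. Otherwise, $j$ and $j'$ correspond to the same $l \in I$ by (2), so \eqref{eq:sines} applies to them. As $a_j \neq 0$, only the stated sign is possible.
\end{proof}

We will use two evident properties of $\Sigma$. If a non-zero element of $\Sigma$ is the average of some elements of $\Sigma$, then all of them are equal to it. If the sum of two elements of $\Sigma$ is non-zero, then it determines them up to order.

We call a cycle \emph{short} if $x_{j+4} \equiv x_j$ for all $j$ in it. Equivalence of cycles is defined as for orbits, with $\equiv$ in place of equality.

\begin{lem}\label{lem:three}
If $a_{j-1}=a_j=a_{j+1}$ for some $j$, then the cycle of $j$ is short.
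\end{lem}

\begin{proof}
We have $[\sigma_j]=0$ by \eqref{eq:classes}, and $\sigma_{j+1} = \pm\sigma_j$ by Proposition \ref{prop:relations}(3). So $[\sigma_{j+1}]=0$ and $a_{j+2}=a_j$. By induction, $a_l = a_j$ throughout the cycle. Hence $x_l = x_j + \pi e_l$ with $e_l \in \Z$, and $\sigma_l \equiv \pi(e_{l+1}+e_{l-1})$. Since $\sigma_l = \pm\sigma_j$, the parity of $e_{l+1}+e_{l-1}$ does not depend on $l$. Therefore $e_{l+4}-e_l$ is even for all $l$.
\end{proof}

\begin{lem}\label{lem:rigid}
Suppose that no cycle is short and let $a_j \neq 0$. Then the following hold:
\begin{enumerate}
\item If $a_j = \epsilon a_{j'}$ with $\epsilon=\pm1$, then $x_j \equiv \epsilon x_{j'}$.
\item We have $a_{j+1}+a_{j-1} \neq 0$.
\end{enumerate}
\end{lem}

\begin{proof}
If (1) fails, then $x_j - \epsilon x_{j'}$ is an odd multiple of $\pi$ by Proposition \ref{prop:relations}(3), and so $\sigma_j = -\epsilon\sigma_{j'}$. By \eqref{eq:classes}, this gives
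\[ a_{j+1}+a_{j-1}+\epsilon a_{j'+1}+\epsilon a_{j'-1} = 4a_j. \]
Hence $a_{j-1}=a_j=a_{j+1}$, which contradicts Lemma \ref{lem:three}.

For (2), we number the cycle so that $j=0$ and suppose that $a_{-1}=-a_1$. Then $x_1+x_{-1} \in \pi\Z$. Furthermore, $\sigma_1+\sigma_{-1}=0$: this follows from part (1) if $a_1 \neq 0$, and from Proposition \ref{prop:relations}(1) otherwise. By \eqref{eq:classes}, we get $a_2+a_{-2}=-2a_0$, so $a_2=a_{-2}=-a_0$. Part (1) now yields $x_2 \equiv -x_0 \equiv x_{-2}$. In particular $\sigma_2+\sigma_0=0$, which implies that
\[ x_3 \equiv 2(x_0+x_2) - 2(x_1+x_{-1}) + x_{-1} \equiv x_{-1}. \]
So $(x_2,x_3) \equiv (x_{-2},x_{-1})$ and the cycle is short, a contradiction.
\end{proof}

\begin{prop}\label{prop:disjoint}
Suppose that no cycle is short. If $a_j = \pm a_{j'} \neq 0$, then the cycles of $j$ and $j'$ are equivalent.
\end{prop}

\begin{proof}
Let $a_j = \epsilon a_{j'}$. By Lemma \ref{lem:rigid}(1), we have $x_j \equiv \epsilon x_{j'}$ and hence $\sigma_j = \epsilon\sigma_{j'}$. By \eqref{eq:classes},
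\[ a_{j+1}+a_{j-1} = \epsilon a_{j'+1} + \epsilon a_{j'-1}. \]
This sum is non-zero by Lemma \ref{lem:rigid}(2), so the summands on the two sides agree up to order. Thus there are $\delta,\delta' \in \{\pm1\}$ with $a_{j+\delta} = \epsilon a_{j'+\delta'} \neq 0$. Applying Lemma \ref{lem:rigid}(1) again gives $x_{j+\delta} \equiv \epsilon x_{j'+\delta'}$. The sequences $(x_{j+\delta l})_{l \in \Z}$ and $(\epsilon x_{j'+\delta' l})_{l \in \Z}$ both satisfy \eqref{eq:recurrence} and they agree for $l=0,1$, so they agree for all $l$.
\end{proof}

\section{Algebraic independence of traces}\label{sec:independence}

We keep the notation of Section \ref{sec:relations}. By Proposition \ref{prop:relations}(2), we can take $z = (x_l)_{l \in I}$. Here we use the second absolute value $|\cdot|_z$, which is trivial on $\C(k)$.

\begin{lem}\label{lem:transcendental}
For a cycle of a branch that is not short, the trace $T$ of the monodromy is transcendental over $\C(k)$.
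\end{lem}

\begin{proof}
Let $j$ lie in the cycle. If $a_j \neq 0$, then $[\sigma_j] \neq 0$ by \eqref{eq:classes} and Lemma \ref{lem:three}. So $|\sigma_j|_z = \kappa$, and $|b_j|_z=\kappa$ by \eqref{eq:circle}. If $a_j=0$, then $\sigma_j=0$ and $b_j = 2 \pm k$ by Proposition \ref{prop:relations}(1), so $|b_j|_z=1$. The second case cannot occur for both $j$ and $j+1$, since $\sigma_{j+1}=0$ would then give $a_{j+2}=0$, contrary to Lemma \ref{lem:three}.

The cycle has length at least $3$. Expanding \eqref{eq:monodromy}, we find that
\[ T = \sum_{\mu} (-1)^{\#\mu} \prod_{j \text{ not covered by } \mu} b_j, \]
where $\mu$ runs over all sets of disjoint pairs $\{j,j+1\}$ in the cycle. Each such pair contains an index at which $|b_j|_z=\kappa$. Hence the term with $\mu = \emptyset$ is strictly larger than all the others and $|T|_z>1$. But a non-zero element that is algebraic over $\C(k)$ has absolute value $1$.
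\end{proof}

\begin{prop}\label{prop:traces}
Let $x$ be a branch whose cycles $J_1,\hdots,J_N$ are pairwise inequivalent and not short. Then their traces $T_1,\hdots,T_N$ are algebraically independent over $\C(k)$.
\end{prop}

\begin{proof}
Let $I_s$ be the set of $l \in I$ such that $a_j = \pm a_l$ for some $j \in J_s$, and let $z^{(s)} = (x_l)_{l \in I_s}$. The sets $I_s$ are pairwise disjoint by Proposition \ref{prop:disjoint}. By \eqref{eq:circle}, the trace $T_s$ is algebraic over $\C(k,z^{(s)})$.

Suppose that $T_s$ is algebraic over the field generated over $\C(k)$ by the other traces. Then it is also algebraic over the field generated over $\C(k)$ by the tuples $z^{(s')}$ with $s' \neq s$. The coordinates of $z$ are algebraically independent over $\C(k)$ by Proposition \ref{prop:independent}, so $T_s$ is algebraic over $\C(k)$. This contradicts Lemma \ref{lem:transcendental}.
\end{proof}

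\begin{proof}[Proof of Theorem \ref{thm:independence}]
Fix a pattern with $N$ cycles and a non-zero polynomial $P$ in $N+1$ variables over $\Q$. The points of $\C \times \C^J$ at which no cycle is short and no two cycles are equivalent form an open set. Let $B$ be its analytic subset defined by \eqref{eq:configuration} and by $P(k,T_1,\hdots,T_N)=0$. By Proposition \ref{prop:traces}, the set $B$ does not contain the graph of a branch. By Lemma \ref{lem:spread}, the coordinate $k$ takes only countably many values on $B$. There are countably many choices for the pattern and for $P$, and we add all the resulting real values of $k$ to $E$.
\end{proof}

\end{document}
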